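\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,esint}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\di}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cW}{\mathcal W}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Elliptic systems and uniform rectifiability]{Square function estimates for second order elliptic systems characterize uniform rectifiability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Omega\subset\R^n$, $n\ge2$, be an open set with Ahlfors regular boundary and interior corkscrews, and let $\cL$ be any constant coefficient system satisfying the Legendre--Hadamard condition. We prove that $\partial\Omega$ is uniformly rectifiable if and only if bounded solutions of $\cL$ and of its transpose satisfy Carleson measure estimates, and if and only if the square functions of solutions are controlled by their nontangential maximal functions. The result covers the Lam\'e system for every Poisson ratio, and equations with complex coefficients. On uniformly rectifiable boundaries we also prove these estimates for variable coefficients satisfying a Carleson condition of arbitrary size, with no symmetry or structural assumption.

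The known proofs that such estimates imply uniform rectifiability rely on elliptic measure, which has no analogue for systems. We use instead a duality argument, a gradient bound for potentials vanishing on an Ahlfors regular set, and a Rellich identity.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns square function estimates for solutions of elliptic systems, and the geometry of the boundaries on which they can hold. For real scalar equations this relationship is described in \cite{HMM1,GMT,AGMT}.

Let $n\ge2$ and $d=n-1$. Throughout, $\Omega\subset\R^n$ is an open set, not necessarily connected, whose boundary $E=\partial\Omega$ is Ahlfors regular. That is, $\sigma=\mathcal H^d|_E$ satisfies $\sigma(B(x,r))\approx r^d$ for $x\in E$ and $0<r<\diam E$. The \emph{corkscrew condition} asks that, for the same $x$ and $r$, the set $\Omega\cap B(x,r)$ contain a ball of radius $c_0r$. It holds for the complement of any Ahlfors regular set. We write $\delta(Y)=\dist(Y,E)$ and consider operators
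\begin{equation}\label{ES}
\cL u=\partial_i(A_{ij}\partial_ju)+B_i\partial_iu,\qquad u:\Omega\to\R^N,
\end{equation}
where $A_{ij},B_i$ are real $N\times N$ matrices and repeated indices are summed from $0$ to $n-1$. Complex coefficients are included by separating real and imaginary parts. Our ellipticity assumption is the {\bf Legendre--Hadamard} condition
\begin{equation}\label{LH}
A_{ij}^{\alpha\beta}p^\alpha p^\beta q_iq_j\ge\kappa|p|^2|q|^2\quad(p\in\R^N,\ q\in\R^n),\qquad |A|\le\kappa^{-1}.
\end{equation}
When $A$ is constant and $B=0$, the transpose of $\cL$ is $\cL^*u=A_{ij}^T\partial_i\partial_ju$.

\medskip\noindent{\bf Example.} The Lam\'e operator of isotropic elasticity is
\begin{equation}\label{Lame}
\cL u=\nabla\cdot\big(\lambda(\nabla\cdot u)I+\mu(\nabla u+(\nabla u)^T)\big).
\end{equation}
It satisfies \eqref{LH} when $\lambda,\mu$ are bounded and $\mu$, $\lambda+2\mu$ have a positive lower bound.
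\medskip

For symmetric constant coefficient systems, the square function $S$ was compared with the nontangential maximal function on Lipschitz domains by Dahlberg, Kenig, Pipher and Verchota \cite{DKPV}. Hofmann, Martell and Mayboroda \cite{HMM2} transferred the upper bound for $S$ to uniformly rectifiable boundaries. Dindo\v s, Hwang and Mitrea \cite{DHM} treated systems on Lipschitz graph domains whose coefficients satisfy the Carleson condition of Kenig and Pipher \cite{KP}. Their upper bound for $S$ requires the normalization $A_{0j}=\delta_{0j}I$ together with Legendre ellipticity, as do the results of \cite{D}. For \eqref{Lame} they verify this when the Poisson ratio is below $0.396$.

In the opposite direction, Garnett, Mourgoglou and Tolsa \cite{GMT} proved that Carleson measure estimates for bounded harmonic functions force $E$ to be uniformly rectifiable, as conjectured in \cite{HMM1}. Their theorem has been extended to certain real scalar operators with variable coefficients \cite{AGMT}, to quantitative Fatou theorems \cite{BH}, and to the heat equation \cite{BHHW}; see also \cite{HMMTZ}. These arguments all pass through harmonic, elliptic or caloric measure, and so depend on the maximum principle. To our knowledge no such converse has been proved for the Lam\'e system or for equations with genuinely complex coefficients. Our main theorem gives it for all systems with constant coefficients. The functions $S_a$ and $\tilde N_a$ are defined in Section~\ref{S2}.

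\begin{theorem}\label{T1}
Let $\Omega$ have Ahlfors regular boundary and satisfy the corkscrew condition. Let $A$ be constant and satisfy \eqref{LH}, and let $B=0$. The following are equivalent. In $(b)$--$(d)$, a solution means a solution in $\Omega$ of either $\cL u=0$ or $\cL^*u=0$, and $x\in E$, $0<r<\diam E$ are arbitrary.
\begin{itemize}
\item[$(a)$] $E$ is uniformly rectifiable.
\item[$(b)$] For some $p\in[2,\infty)$, $a\ge2$ and $C$, every solution satisfies
\begin{equation}\label{SN}
\|S_au\|_{L^p(\sigma)}\le C\|\tilde N_au\|_{L^p(\sigma)}.
\end{equation}
\item[$(c)$] For some $C$, every bounded solution satisfies
\begin{equation}\label{CME}
\int_{\Omega\cap B(x,r)}|\nabla u|^2\delta\,dY\le Cr^d\|u\|_{L^\infty(\Omega)}^2.
\end{equation}
\item[$(d)$] For each $\eps>0$ there is $C_\eps$ such that every solution with $|u|\le1$ satisfies
\begin{equation}\label{Fatou}
\int_{\{Y\in\Omega\cap B(x,r):\ \delta|\nabla u|>\eps\}}\frac{dY}{\delta}\le C_\eps r^d.
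\end{equation}
\end{itemize}
\end{theorem}

\noindent{\it Remark 1.} The main assertion is that each of $(b)$, $(c)$, $(d)$ implies $(a)$. For this part it is enough that $A_{ij}q_iq_j$ be invertible for $q\ne0$. As in \cite{AGMT}, we need the hypothesis for both $\cL$ and $\cL^*$. The proof does not use the Riesz transform theorem of \cite{NTV}, on which \cite{GMT} is based.

\smallskip\noindent{\it Remark 2.} The $\eps$-approximability of bounded solutions also implies $(a)$. Indeed, suppose that for each $\eps'>0$ and each solution with $|u|\le1$ there is $\varphi$ with $|u-\varphi|\le\eps'$ and $\int_{\Omega\cap B(x,r)}|\nabla\varphi|\le C_{\eps'}r^d$ for all $x\in E$, $r>0$. Interior estimates and Poincar\'e's inequality give $|\nabla u(Y)|\lesssim\eps'/\delta(Y)+\fint_{B(Y,\delta(Y)/2)}|\nabla\varphi|$. Taking $\eps'\ll\eps$ yields $(d)$.
\smallskip

In two important cases the transpose plays no role.

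\begin{corollary}\label{C1}
Let $\Omega$ be as in Theorem~\ref{T1}. Let $\cL$ be either the Lam\'e operator with constant moduli $\mu>0$, $\lambda+2\mu>0$, or a scalar operator $a_{ij}\partial_i\partial_j$ with complex constants satisfying $\operatorname{Re}a_{ij}q_iq_j>0$ for real $q\ne0$. Then $E$ is uniformly rectifiable if and only if \eqref{CME} holds for bounded solutions of $\cL u=0$.
\end{corollary}

The estimates themselves hold for variable coefficients. The next theorem removes the normalization and the Legendre condition from the upper bound for $S$ in \cite{DHM}. It applies on all uniformly rectifiable boundaries, and the Carleson norm need not be small.

\begin{theorem}\label{T2}
Let $E=\partial\Omega$ be uniformly rectifiable. Assume that $A$ is locally Lipschitz in $\Omega$ and satisfies \eqref{LH}, and that the measure
\begin{equation}\label{Car}
d\mathfrak m=\Big[\sup_{B(Y,\delta(Y)/2)}\big(|\nabla A|+|B|\big)\Big]^2\delta(Y)\,dY
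\end{equation}
satisfies $\mathfrak m(\Omega\cap B(x,r))\le\|\mathfrak m\|_{\mathcal C}\,r^d$ for $x\in E$, $r>0$, with $\|\mathfrak m\|_{\mathcal C}<\infty$. Then every weak solution $u\in W^{1,2}_{\rm loc}(\Omega)$ of $\cL u=0$ satisfies \eqref{CME}, and satisfies \eqref{SN} for all $0<p<\infty$ and $a\ge2$. The constants depend only on $n,N,\kappa,p,a,\|\mathfrak m\|_{\mathcal C}$ and the uniform rectifiability constants.
\end{theorem}

In particular this applies to inhomogeneous isotropic materials with any Poisson ratio. We do not prove a converse for variable coefficients.

The proof of the converse runs as follows. By the Hahn--Banach theorem, \eqref{Fatou} allows us to complete a suitable source $\di F$, by a measure of much smaller mass, to the source of a potential $W$ that vanishes on $E$. This $W$ replaces the Green function. It has no sign, but we show that its gradient is nontangentially bounded on most of $E$. Pairing $W$ with a similar potential for the transposed system then shows that $W$ is nearly affine at most scales where $E$ is far from bounding a half-space. If there were many such scales, the correcting measure could not be small. The passage from small second derivatives to half-spaces is modelled on the scalar argument of \cite{LV,HLMN}. The use of annihilating measures is in the spirit of Bishop's Rudin--Carleson theorem \cite{Bi}.

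Section~\ref{S2} collects definitions and known results. In Section~\ref{S3} we set up the dual problem and prove Theorem~\ref{T1}, assuming Theorem~\ref{T2} and Proposition~\ref{P:aff}. Section~\ref{S4} proves Theorem~\ref{T2}. Section~\ref{S5} contains the gradient bound, which is used in Section~\ref{S6} to prove Proposition~\ref{P:aff}. Section~\ref{S7} deals with Corollary~\ref{C1}.

\section{Definitions and background results}\label{S2}

\subsection{Nontangential maximal and square functions}
For $a\ge2$ and $x\in E$ let $\Gamma_a(x)=\{Y\in\Omega:|Y-x|<a\delta(Y)\}$. With $w(Y)=(\fint_{B(Y,\delta(Y)/2)}|u|^2)^{1/2}$, set
\[
\tilde N_au(x)=\sup_{\Gamma_a(x)}w,\qquad
S_au(x)=\Big(\int_{\Gamma_a(x)\cap\{\delta<\diam E\}}|\nabla u|^2\delta^{2-n}\,dY\Big)^{1/2}.
\]
Different apertures give comparable $L^p$ norms of $\tilde N_au$.

\subsection{Dyadic cubes and the Carleson condition}
We use the dyadic cubes on $E$ from \cite{Ch,DS}, as recalled in \cite[Section 2]{HLMN}. The length $\ell(Q)$ halves from one generation to the next, and we normalize it so that
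\[
\diam Q\le\ell(Q),\qquad E\cap B(x_Q,a_0\ell(Q))\subset Q\subset B(x_Q,\ell(Q)).
\]
Only generations with $\ell(Q)\le2\diam E$ are used. Inclusion between cubes always means descent. A \emph{tree} with top $R$ is a family of subcubes of $R$ containing, with each member, all its ancestors in $R$. A family $\cB$ is \emph{Carleson} if $\sum_{Q\in\cB,\,Q\subset R}\sigma(Q)\le C\sigma(R)$ for every $R$. For $0<\gamma<1$ put
\[
U_Q^\gamma=\{Y\in\Omega:\ |Y-x_Q|<\ell(Q)/\gamma,\ \delta(Y)>\gamma\ell(Q)\}.
\]
For fixed $\gamma$ these sets have bounded overlap.

\begin{lemma}\label{L:pack}
Let $G\subset\R^n$ and $M\ge1$. Consider the cubes $Q$ such that $\dist(Q,G)\le M\ell(Q)$ and $\dist(y_Q,G)\ge\ell(Q)/M$ for some $y_Q\in E\cap B(x_Q,M\ell(Q))$. They form a Carleson family, with a constant independent of $G$.
\end{lemma}

\begin{proof}
The sets $E\cap B(y_Q,\ell(Q)/2M)$ have measure $\approx\sigma(Q)$. On them $\dist(\cdot,G)\approx\ell(Q)$, so they have bounded overlap.
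\end{proof}

A \emph{$(J,\eta)$-tower} in $\cB$ consists of a cube $Q_0$ with $100\ell(Q_0)<\diam E$ and finite families $\cF_1,\dots,\cF_J\subset\cB$ of subcubes of $Q_0$ with these properties: the cubes of each $\cF_j$ are disjoint, each cube of $\cF_{j+1}$ is a strict descendant of a cube of $\cF_j$, and $\sigma(Q_0\setminus\bigcup\cF_J)\le\eta\,\ell(Q_0)^d$. The following is standard (cf.\ \cite{NTV}).

\begin{lemma}\label{L:tower}
If $\cB$ contains no $(J,\eta)$-tower for some $J\ge2$ and $\eta\in(0,1)$, then $\cB$ is Carleson.
\end{lemma}

\begin{proof}
Let $100\ell(Q)<\diam E$. Let $\cF_j(Q)$ consist of the cubes of $\cB$ in $Q$ having exactly $j-1$ strict ancestors from $\cB$ in $Q$. If $\sigma(Q\setminus\bigcup\cF_J(Q))<\eta\ell(Q)^d$, deleting all sufficiently small cubes leaves a tower. Hence $\sigma(\bigcup\cF_J(Q))\le(1-c\eta)\sigma(Q)$. Iterating gives $\sum_j\sigma(\bigcup\cF_j(Q))\lesssim(J/\eta)\sigma(Q)$. The larger cubes form a bounded number of generations.
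\end{proof}

\subsection{Uniform rectifiability}
The set $E$ is uniformly rectifiable if it has big pieces of Lipschitz images of $\R^d$; see \cite{DS}. We need one sufficient and one necessary condition.

Call $Q$ \emph{$\eps_0$-good} if there is an open half-space $H$ with $\dist(x_Q,\partial H)\le3\ell(Q)$ such that, inside $B(x_Q,\ell(Q)/\eps_0)$, the set $H$ does not meet $E$ and every point of $\partial H$ is within $\eps_0\ell(Q)$ of $E$. Otherwise call $Q$ \emph{$\eps_0$-bad}.

\begin{theorem}[{\cite[Proposition 1.17]{HLMN}}]\label{T:WHSA}
If the $\eps_0$-bad cubes form a Carleson family for every $\eps_0\in(0,1)$, then $E$ is uniformly rectifiable.
\end{theorem}

\begin{theorem}[{\cite[Lemma 2.2]{HMM1}}]\label{T:corona}
Let $E$ be uniformly rectifiable, $\eta\ll1$ and $K\gg1$. The cubes can be partitioned into a Carleson family and a collection of trees whose tops form a Carleson family, with the following property. For each tree there is a Lipschitz graph $\Sigma$, with constant at most $\eta$, such that for every $Q$ in the tree, every point of $E$ in $B(x_Q,K\ell(Q))$ is within $\eta\ell(Q)$ of $\Sigma$, and every point of $\Sigma$ in that ball is within $\eta\ell(Q)$ of $E$.
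\end{theorem}

\subsection{Basic estimates}
Let $A$ be constant with $A_{ij}q_iq_j$ invertible for $q\neq0$, and let $B=0$. Then $\cL$ has an even fundamental matrix $\Phi$, real analytic off the origin and homogeneous of degree $2-n$, up to a logarithm if $n=2$. The matrix $\Phi^T$ is fundamental for $\cL^*$, and $\Phi*\cL v=v$ for compactly supported distributions $v$; see \cite{M}. Let $\phi$ be a radial mollifier supported in $B(0,1)$ and put $\Phi_r=\Phi*\phi_r$. Homogeneity and Taylor's formula give
\begin{align}
|\nabla^k\Phi_r(Z)|&\lesssim(r+|Z|)^{2-n-k}\qquad(k\ge1),\label{k1}\\
|\nabla^k(\Phi-\Phi_r)(Z)|&\lesssim
\begin{cases}r^2|Z|^{-n-k},&|Z|\ge2r,\\ r^{1/2}|Z|^{3/2-n-k},&|Z|<2r,\end{cases}\label{k2}\\
|\Phi(Z)-\Phi(Z')|&\lesssim|Z-Z'|^{1/2}\big(|Z|^{3/2-n}+|Z'|^{3/2-n}\big).\label{k3}
\end{align}
If $\zeta\in C_c^\infty(B(0,1))$ equals $1$ near $0$, then $\mathsf k=\delta_0I-\partial_i\partial_j(\zeta\Phi)A_{ij}$ is smooth. With $\mathsf k_r=r^{-n}\mathsf k(\cdot/r)$, every solution in $B(X,r)$ satisfies
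\begin{equation}\label{mean}
u(X)=\int\mathsf k_r(Y-X)u(Y)\,dY,\qquad |\nabla u(X)|\lesssim\frac1r\fint_{B(X,r)}|u|.
\end{equation}

The kernel $\nabla\Phi$ is smooth, odd and homogeneous of degree $-d$. It therefore defines an $L^2$ bounded singular integral on every Lipschitz graph $\Sigma$ with constant at most $1$ \cite{DS}. The maximal truncations are of weak type for finite measures $\omega$ on $\R^n$ \cite[Theorem 2.21]{T}. Since $\nabla\Phi_r$ differs from a truncated kernel by $O(r(r+|Z|)^{-n})$,
\begin{equation}\label{weak}
\mathcal H^d\Big\{z\in\Sigma:\ \sup_{r>0}|\nabla\Phi_r^T*\omega(z)|>t\Big\}\le\frac Ct\,|\omega|(\R^n).
\end{equation}

If \eqref{LH} holds, $\cL$ has a Dirichlet Green matrix $G^A(X,Y)$ in $\R^n_+$. It is smooth off the diagonal up to the boundary, and vanishes when $X$ or $Y$ is on the boundary. It is homogeneous of degree $2-n$ and invariant under horizontal translations, and
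\begin{equation}\label{Green}
|\nabla_X^k\nabla_Y^lG^A(X,Y)|\le C|X-Y|^{2-n-k-l}\qquad(k+l\ge1),
\end{equation}
with $C=C(n,N,\kappa,k,l)$; see \cite{DMMM,MMS}.

Finally, under the assumptions of Theorem~\ref{T2} we have $|\nabla A|+|B|\lesssim1/\delta$. Solutions then belong to $W^{2,q}_{\rm loc}$ for all $q<\infty$ and satisfy Caccioppoli's inequality \cite[Section 2]{DHM}:
\begin{equation}\label{Cacc}
\delta(Y)^2\fint_{B(Y,\delta(Y)/8)}|\nabla u|^2\lesssim w(Y)^2.
\end{equation}

\section{The dual problem and the proof of the main theorem}\label{S3}

In this section and in Sections~\ref{S5}--\ref{S6}, $A$ is constant with $A_{ij}q_iq_j$ invertible for $q\neq0$, and $B=0$. A constant is \emph{structural} if it depends only on $\cL$ and on the Ahlfors regularity and corkscrew constants.

\begin{definition}
The operator $\cL$ has property {\rm(F)} if for each $\eps>0$ there is $C_\eps$ such that \eqref{Fatou} holds whenever $x\in E$, $0<r<\diam E$, $\cL u=0$ in $\Omega$, and $|u(Y)|\le(1+|Y-x|/r)^{-d}$.
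\end{definition}

\begin{theorem}\label{T:conv}
If $\Omega$ satisfies the corkscrew condition and both $\cL$ and $\cL^*$ have property {\rm(F)}, then $E$ is uniformly rectifiable.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{T1}]
By Theorem~\ref{T2}, $(a)$ implies $(b)$ and $(c)$. Chebyshev's inequality shows that $(c)$ implies $(d)$, and $(d)$ contains (F). Assume $(b)$ and let $u$ be as in the definition of (F). Then $\tilde N_au(y)\lesssim(1+|y-x|/r)^{-d}$, so Fubini's theorem and H\"older's inequality give
\[
\int_{\Omega\cap B(x,r)}|\nabla u|^2\delta\lesssim\int_{B(x,3r)}(S_au)^2\,d\sigma\lesssim r^{d(1-2/p)}\|\tilde N_au\|_{L^p}^2\lesssim r^d.
\]
Thus (F) holds in this case too, and Theorem~\ref{T:conv} gives $(a)$.
\end{proof}

We turn to Theorem~\ref{T:conv}, whose hypotheses we now assume. Fix $\eps_0\in(0,1)$ and let $\cB$ be the family of $\eps_0$-bad cubes. By Theorem~\ref{T:WHSA} and Lemma~\ref{L:tower}, it suffices to find $J,\eta$ for which $\cB$ contains no $(J,\eta)$-tower. Given a tower, we translate and dilate so that
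\[
x_{Q_0}=0,\qquad\ell(Q_0)=1,\qquad\diam E>100.
\]

Let $\hat\sigma$ be the sum of $\sigma$ and Lebesgue measure on $\Omega^c$. An $\R^N$-valued measure $\omega$ supported in $B(0,12)$ is called \emph{regular} if it has a continuous density $h$ in $\Omega$ and the positive measure
\[
\omega^*=\mathbf 1_{\Omega^c}|\omega|+\mathbf 1_\Omega(Y)\Big(\sup_{B(Y,\delta(Y)/2)}|h|\Big)dY
\]
is finite. We put $\|\omega\|_*=\omega^*(\R^n)$ and $M\omega(x)=\sup_{r>0}r^{-d}\omega^*(B(x,r))$. Vitali's covering lemma gives
\begin{equation}\label{HL}
\sigma\{M\omega>t\}\lesssim\|\omega\|_*/t.
\end{equation}
For a field $F$ with values in $\R^{N\times n}$, write $[F]=\int|F|/\delta\,dY$.

\begin{lemma}\label{L:dual}
There is a function $\Psi\ge1$ with $\Psi(t)/t\to0$ as $t\to\infty$, depending only on structural constants and on the $C_\eps$, with the following property. Let $F\in C_c^1(\Omega\cap B(0,3))$, $|F|\le1$ and $[F]\le t$. Then there is a regular measure $\omega$ with $\|\omega\|_*\le\Psi(t)$ such that $\nu=\di F+\omega$ satisfies
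\begin{equation}\label{annih}
\int\big(\Phi*(g\hat\sigma)\big)\cdot d\nu=0
\end{equation}
for all bounded $g$ vanishing outside $B(0,5)$ with $\int g\,d\hat\sigma=0$. Consequently, for a suitable constant $c$, the potential $W=\Phi^T*\nu+c$ vanishes $\hat\sigma$-a.e.\ in $B(0,5)$. The same holds with $\Phi$ and $\Phi^T$ interchanged.
\end{lemma}

\begin{proof}
For such $g$, the function $u=\Phi*(g\hat\sigma)$ is continuous by \eqref{k3}. It solves $\cL u=0$ in $\Omega$ and outside $\overline{B(0,5)}$. Let $\|u\|$ be its maximum on $\overline{B(0,10)}$.

Take $\zeta\in C_c^\infty(B(0,8))$ equal to $1$ on $B(0,7)$. The function $f=\cL((1-\zeta)u)$ is supported in $\{7\le|Y|\le8\}$, and $|f|\lesssim\|u\|$ by \eqref{mean}. Since $f=g\hat\sigma-\cL(\zeta u)$, we have $\int f=0$ and $\Phi*f=(1-\zeta)u$. Hence $|u(Y)|\lesssim\|u\|(1+|Y|)^{-d}$ everywhere. Property (F) and \eqref{mean} now give
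\[
\Big|\int F\cdot\nabla u\Big|\le C\|u\|\inf_{\eps>0}(\eps t+C_\eps).
\]
The infimum is $o(t)$. By the Hahn--Banach and Riesz theorems, there is a measure $\omega_0$ on $\overline{B(0,10)}$, of mass at most $C\inf_\eps(\eps t+C_\eps)$, such that $\int F\cdot\nabla u=\int u\cdot d\omega_0$ for all these $u$.

Let $\omega$ equal $\omega_0$ on $\Omega^c$ and have density
\[
h(Y)=\int_\Omega\mathsf k_{\delta(X)/8}(Y-X)^T\,d\omega_0(X)
\]
in $\Omega$. By \eqref{mean}, $\int u\cdot d\omega=\int u\cdot d\omega_0$, which gives \eqref{annih}. Fubini's theorem gives $\|\omega\|_*\lesssim|\omega_0|(\R^n)$.

Finally, $\int_{B(0,5)}|\Phi(x-Y)|\,d\hat\sigma(x)$ is locally bounded in $Y$. Thus $\Phi^T*\nu$ converges absolutely $\hat\sigma$-a.e.\ in $B(0,5)$, and \eqref{annih} says that it is orthogonal there to all $g$ of mean zero.
\end{proof}

The next lemma provides test functions for \eqref{annih}. It is the only place where the corkscrew condition is used.

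\begin{lemma}\label{L:test}
There are structural constants $c_1,C$ such that for $x\in E$ and $0<s\le1$ the following holds. There is a bounded $g$, supported in $B(x,s)$ and with $\int g\,d\sigma=0$, such that $\psi=\Phi*(g\sigma)$ satisfies
\begin{equation}\label{psi}
|\psi(Y)|\le C(1+|Y-x|/s)^{-n},\qquad|\psi(Y)-\psi(Y')|\le C(|Y-Y'|/s)^{1/2}.
\end{equation}
There is also a $C^1$ field $F$, supported in $\Omega\cap B(x,s)\cap\{\delta\ge c_1s\}$, with
\[
|F|\le1,\qquad|\nabla F|\le C/s,\qquad\int\psi\cdot\di F\ge c_1s^d.
\]
\end{lemma}

\begin{proof}
By scaling take $x=0$, $s=1$. Let $B(Z,c_0)\subset\Omega\cap B(0,1)$. By Ahlfors regularity there are points $z_1,\dots,z_{n+2}\in E\cap B(0,1/2)$ at mutual distances $\gtrsim1$. For small $\rho$, let $\sigma_i$ be the normalized restriction of $\sigma$ to $B(z_i,\rho)$, and let $y_i$ be its barycenter. Choose a unit vector $b\in\R^{n+2}$ with $\sum b_i=0$ and $\sum b_iy_i=0$. Fix a unit vector $e\in\R^N$ and put
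\[
\psi=\sum b_i(\Phi*\sigma_i)e,\qquad\psi_0=\sum b_i\Phi(\cdot-y_i)e.
\]
The function $\psi_0$ is analytic on the connected set $\R^n\setminus\{y_i\}$, and $\cL\psi_0=\sum b_i\delta_{y_i}e\ne0$. So it is not constant on $B(Z,c_0/2)$. The parameters $(y_i,b,Z)$ range over a compact set of such configurations. Hence $\sup_{B(Z,c_0/2)}|\nabla\psi_0|\ge c$, with $c>0$ structural and independent of small $\rho$.

On that ball $|\nabla\psi-\nabla\psi_0|\lesssim\rho$. Fix $\rho$ so that $|\nabla\psi|\ge c/2$ at some point of the ball. Since $|\nabla^2\psi|\lesssim1$ nearby, a bump function times a constant matrix serves as $F$. The bounds \eqref{psi} follow from \eqref{k3} and the vanishing of the moments of order $0$ and $1$ of $\sum b_i\sigma_i$.
\end{proof}

Say that $W$ is \emph{$\theta$-affine at $Q$} if there is an affine map $P$ with
\[
\fint_{B(x_Q,2\ell(Q))}|W-P|\,dY\le\theta\,\ell(Q).
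\]
The following is proved in Section~\ref{S6}.

\begin{proposition}\label{P:aff}
Given $T\ge1$ and $\theta,\eta\in(0,1)$, there is $J_0$ such that the following holds for every normalized tower in $\cB$ with $J\ge J_0$ layers. Let $\nu$ be regular with $\|\nu\|_*\le T$, and let $W=\Phi^T*\nu+c$ vanish $\hat\sigma$-a.e.\ in $B(0,5)$. Then, outside a set of measure at most $\eta$, each point of $Q_0$ lies in at most $\eta J$ cubes of $\cF_1\cup\dots\cup\cF_J$ at which $W$ is not $\theta$-affine.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{T:conv}]
We use parameters $\eta_0,T,\tau,\theta,J_1$, chosen in this order. Here $\eta_0$ is a small structural constant, $T\ge1$ is large, $\tau<a_0/8$ and $\theta$ are small, and $J_1$ is a large even integer. Put
\[
m=\lceil T\tau^{-d}\rceil,\qquad J=mJ_1,\qquad\eta=\min\{\eta_0,1/(4m)\}.
\]
Suppose that $\cB$ contains a $(J,\eta)$-tower. Implicit constants below are structural.

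\smallskip\emph{Step 1: the potential.}
Call the cubes of $\cF_{iJ_1}$, $1\le i\le m$, \emph{active}. For active $Q$ let $s_Q=\tau\ell(Q)$, and let $\psi_Q,F_Q$ be given by Lemma~\ref{L:test} at $(x_Q,s_Q)$. Put $D_Q=B(x_Q,a_0\ell(Q)/2)$. Disjoint cubes have disjoint balls $D_Q$. If $Q'\subsetneq Q$ are active and $J_1$ is large, then $\delta<c_1s_Q$ on $D_{Q'}$. So the $F_Q$ have disjoint supports, and their sum $F$ satisfies $|F|\le1$ and
\[
[F]+\|\di F\|_*\le C\sum s_Q^d\le C_1T,
\]
with $C_1$ structural. Choose $T$ so that $\Psi(C_1T)\le\eta_0T$. Lemma~\ref{L:dual} gives $\omega$, $\nu=\di F+\omega$ and $W$, with $\|\omega\|_*\le\eta_0T$ and $\|\nu\|_*\le(C_1+1)T$.

By \eqref{HL} there is $K_1\approx T/\eta_0$ with $\sigma\{M\nu>K_1\}\le\eta_0$. Let $G$ be the set of points of $\bigcup\cF_J$ at which $M\nu\le K_1$ and the conclusion of Proposition~\ref{P:aff} holds. For $J_1$ large, $\sigma(Q_0\setminus G)\le3\eta_0$. Let $\mathcal A$ be the family of active cubes meeting $G$, and write
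\[
\nu=\sum_{Q\in\mathcal A}\di F_Q+\tilde\omega.
\]
The other active cubes of each layer are disjoint subsets of $Q_0\setminus G$. Therefore
\begin{equation}\label{upper}
|\tilde\omega|(\R^n)\le\eta_0T+Cm\tau^d\sigma(Q_0\setminus G)\lesssim\eta_0T.
\end{equation}

\smallskip\emph{Step 2: disjoint regions.}
Let $Q\in\mathcal A\cap\cF_{iJ_1}$. If $i<m$, consider the cubes $S\subset Q$ that meet $G$, at which $W$ is $\theta$-affine, and that belong to some $\cF_j$ with $(i+\frac12)J_1\le j<(i+1)J_1$. Let $\mathcal S(Q)$ consist of the maximal ones. If $i=m$, let $\mathcal S(Q)$ be empty. Note that $\ell(S)\le2^{-J_1/2}\ell(Q)$ for $S\in\mathcal S(Q)$. Define
\[
R_Q=D_Q\setminus\bigcup_{S\in\mathcal S(Q)}B(x_S,\tfrac32\ell(S)).
\]
When $i<m$, the family $\mathcal S(Q)$ covers $Q\cap G$, because $\eta J\le J_1/4$. So any $Q'\in\mathcal A$ with $Q'\subsetneq Q$ lies in some $S\in\mathcal S(Q)$, and then $D_{Q'}\subset B(x_S,\frac32\ell(S))$. It follows that the sets $R_Q$, $Q\in\mathcal A$, are pairwise disjoint. For large $J_1$ we also have $2\ell(S)<c_1s_Q$ for all $S\in\mathcal S(Q)$. Hence $\supp F_Q$ misses the balls $B(x_S,2\ell(S))$, and $\supp F_Q\subset R_Q$.

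\smallskip\emph{Step 3: each region carries mass.}
Fix $Q\in\mathcal A$. Let $\zeta$ be a standard cutoff, equal to $1$ on $\frac12D_Q$ and supported in $D_Q$. Let $\varphi_S$ be standard cutoffs, equal to $1$ on $B(x_S,\frac32\ell(S))$ and supported in $B(x_S,2\ell(S))$. Order $\mathcal S(Q)$ by decreasing length and, as in \cite{HP}, put
\[
\xi_S=\varphi_S\prod_{S'\text{ before }S}(1-\varphi_{S'}),\qquad\xi=\prod_S(1-\varphi_S)=1-\sum_S\xi_S.
\]
The supports of the $\varphi_S$ of one generation have bounded overlap. Summing over generations gives $|\nabla^2\xi_S|\lesssim\ell(S)^{-2}$.

By \eqref{annih}, $\int\psi_Q\cdot d\nu=0$. The function $\zeta\xi$ vanishes off $R_Q$ and equals $1$ on $\supp F_Q$. Writing $1=\zeta\xi+(1-\zeta)+\sum\zeta\xi_S$, we obtain
\begin{equation}\label{three}
c_1s_Q^d\le C|\tilde\omega|(R_Q)+\Big|\int(1-\zeta)\psi_Q\cdot d\nu\Big|+\sum_S\Big|\int\xi_S\zeta\psi_Q\cdot d\nu\Big|.
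\end{equation}
Since $Q$ contains a point where $M\nu\le K_1$, the decay in \eqref{psi} bounds the middle term by $CK_1s_Q^n/\ell(Q)=CK_1\tau s_Q^d$.

For the last term, let $P$ be the affine map associated with $S$. Then $\nu=\cL^*(W-P)$, so
\[
\Big|\int\xi_S\,d\nu\Big|\lesssim\ell(S)^{-2}\int_{B(x_S,2\ell(S))}|W-P|\lesssim\theta\,\ell(S)^d.
\]
Also $|\nu|(B(x_S,2\ell(S)))\lesssim K_1\ell(S)^d$, because $S$ meets $G$. By \eqref{psi}, $\zeta\psi_Q$ is bounded and has oscillation $\lesssim(\ell(S)/s_Q)^{1/2}$ on that ball. As $\sum_S\ell(S)^d\lesssim\tau^{-d}s_Q^d$, the last term of \eqref{three} is at most
\[
C\big(\theta+K_1\tau^{-1/2}2^{-J_1/4}\big)\tau^{-d}s_Q^d.
\]
Choose $\tau$, then $\theta$, then $J_1$, so that the last two terms of \eqref{three} total at most $c_1s_Q^d/2$. Then $|\tilde\omega|(R_Q)\gtrsim\tau^d\sigma(Q)$.

Every point of $G$ lies in $m$ cubes of $\mathcal A$. Summing over the disjoint regions gives
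\[
|\tilde\omega|(\R^n)\gtrsim\tau^dm\,\sigma(G)\gtrsim T.
\]
This contradicts \eqref{upper} if $\eta_0$ is small enough.
\end{proof}

\section{Estimates for the square function of a solution}\label{S4}

We begin in $\R^n_+$, where we write $X=(t,x)$ and $Y=(s,y)$. For a dyadic cube $I\subset\R^d$ put
\[
\cW_I=[\ell(I)/2,\ell(I)]\times I,\qquad\cW_I^*=(\ell(I)/C_*,C_*\ell(I))\times C_*I,
\]
where $C_*$ is a large dimensional constant. The coefficients need not be close to any fixed tensor. We therefore freeze them at the point of evaluation, as in \cite{CFL}.

\begin{lemma}\label{L:half}
Let $\mathcal I$ be a finite tree of dyadic cubes in $\R^d$ with top $I_0$. On $\bigcup_{\mathcal I}\cW_I^*$, let $A$ be locally Lipschitz and satisfy \eqref{LH}, and let $v\in W^{2,q}_{\rm loc}$, $q>n$, solve $A_{ij}\partial_i\partial_jv=B_i\partial_iv$. Put $\beta=|\nabla A|+|B|$ and $\alpha_I=\ell(I)\sup_{\cW_I^*}\beta$. If
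\[
\fint_{\cW_I^*}\big(|v|^2+\ell(I)^2|\nabla v|^2\big)\le1\qquad(I\in\mathcal I),
\]
then
\[
\sum_{I\in\mathcal I}\int_{\cW_I}t|\nabla v|^2\le C(n,N,\kappa)\Big(|I_0|+\sum_{I\in\mathcal I}\alpha_I^2|I|\Big).
\]
\end{lemma}

\begin{proof}
\emph{Step 1: reduction.} Let $\eps=\eps(n,N,\kappa)$ be small. Stop at the maximal $I\in\mathcal I$ with $\sum_{I\subset I'\subset I_0}\alpha_{I'}^2>\eps^2$. Repeat this with each child in $\mathcal I$ of a stopping cube as the new top. The total measure of all stopping cubes is at most $\eps^{-2}\sum\alpha_I^2|I|$, and so is that of all new tops. Each stopping cube contributes at most $C|I|$ to the left side. It therefore suffices to prove the bound $C|I_0|$ assuming
\begin{equation}\label{small}
\sum_{I\in\mathcal I,\ I\ni x}\alpha_I^2\le\eps^2\quad\text{for all }x.
\end{equation}

\emph{Step 2: a cutoff.} The function $h(x)=\min_{\mathcal I}(\ell(I)+\dist(x,I))$ is positive and $1$-Lipschitz. Let $\tilde h$ be a smooth regularization, with $h\lesssim\tilde h\le h$ and $|\nabla^k\tilde h|\lesssim h^{1-k}$. Let $\xi$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$, and put
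\[
\chi(t,x)=\xi(4t/\tilde h(x))\,\big(1-\xi(t/\ell(I_0))\big).
\]
Then $\chi$ has compact support in $\R^n_+$ and equals $1$ on each $\cW_I$. On $\mathcal T=\supp\nabla\chi$ we have $t\approx h(x)$ or $t\approx\ell(I_0)$. So $\mathbf 1_{\mathcal T}\,dX/t$ is a Carleson measure of total mass $\lesssim|I_0|$. The same holds for the union of the balls $B(X,t/10)$, $X\in\mathcal T$.

For given dimensional constants $c,C$, the region $\mathcal R=\{ch(x)\le t\le C\ell(I_0)\}$ lies in $\bigcup\cW_I^*$ if $C_*$ is large. By \eqref{small}, $\beta\lesssim\eps/t$ on $\mathcal R$, and $\mathbf 1_{\mathcal R}\beta^2t\,dX$ has Carleson norm $\lesssim\eps^2$.

Let $a_{ij}=A_{00}^{-1}A_{ij}$, so that $a_{00}=I$, and put $D=t+s+|x-y|$. Points $X,Y\in\supp\chi$ can be joined in $\mathcal R$ by rising to height $D$, moving horizontally, and descending. If $|X-Y|<t/2$ they can be joined by a segment. Hence
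\begin{equation}\label{osc}
|a(X)-a(Y)|\lesssim\eps
\begin{cases}|X-Y|/t,&|X-Y|<t/2,\\ (D^2/ts)^{1/4},&\text{otherwise.}\end{cases}
\end{equation}

\emph{Step 3: a representation.} Let $\tilde v=\chi v$ and $\mathsf S^2=\int t|\nabla\tilde v|^2<\infty$. For $X\in\supp\chi$ let $G_X=G^{A(X)}A_{00}(X)$. Then
\[
\tilde v(Z)=\int G_X(Z,Y)\,a_{ij}(X)\partial_i\partial_j\tilde v(Y)\,dY.
\]
Write $\nabla G_X(Y)$ for the $Z$-gradient of $G_X(Z,Y)$ at $Z=X$, and split $a_{ij}(X)=a_{ij}(Y)+(a_{ij}(X)-a_{ij}(Y))$. The difference vanishes for $i=j=0$. So each term containing it has a horizontal derivative, which we integrate by parts. This gives
\begin{equation}\label{rep}
t\nabla\tilde v(X)=\int t\nabla G_X(Y)g(Y)\,dY+O\Big(\int t|\nabla_y\nabla G_X|\,|a(X)-a(Y)|\,|\nabla\tilde v|\,dY\Big).
\end{equation}
Here $g$ collects $a_{ij}\partial_i\partial_j\tilde v$ and the terms in which the derivative falls on $a(Y)$. It is independent of $X$, and by the equation
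\[
|g|\lesssim\beta|\nabla\tilde v|+g_1,\qquad g_1=(s^{-2}|v|+s^{-1}|\nabla v|)\mathbf 1_{\mathcal T}.
\]
The hypothesis on $v$ gives $\int s^3g_1^2\lesssim|I_0|$, and therefore
\begin{equation}\label{g}
\int s^3|g|^2\lesssim\eps^2\mathsf S^2+|I_0|.
\end{equation}

Let $K_X(y)=t\,\partial_s\nabla G_X(0,y)$. By \eqref{Green}, $|\nabla_y^kK_X|\lesssim t(t+|x-y|)^{-n-k}$ for $k=0,1$. The integral $\int\partial_sG_X(Z,(0,y))\,dy$ converges absolutely, since its integrand vanishes for $Z$ on the boundary. By homogeneity and translation invariance it does not depend on $Z$. Hence $\int K_X\,dy=0$. The square function theorem of \cite{CJ} then shows that $\Theta f(X)=\int K_Xf\,dy$ satisfies
\begin{equation}\label{CJ}
\int_{\supp\chi}|\Theta f|^2\,\frac{dX}t\lesssim\|f\|_{L^2(\R^d)}^2.
\end{equation}
Let $P_s$ be a radial mollifier on $\R^d$ at scale $s$, and put $\mathfrak g=\int_0^\infty s\,P_s*g(s,\cdot)\,ds$. For $\|f\|_{L^2}=1$, Cauchy--Schwarz and Carleson's embedding theorem give
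\begin{align*}
\Big|\int\mathfrak g\cdot f\Big|&\lesssim\mathsf S\Big(\int_{\mathcal R}s\beta^2|P_s*f|^2\Big)^{1/2}+\Big(\int s^3g_1^2\Big)^{1/2}\Big(\int_{\mathcal T}\frac{|P_s*f|^2}s\Big)^{1/2}\\
&\lesssim\eps\mathsf S+|I_0|^{1/2}.
\end{align*}
This bounds $\|\mathfrak g\|_{L^2}$.

\emph{Step 4: the remainder.} Define
\[
k(X,Y)=(ts)^{3/4}D^{-n-1/2}+|X-Y|^{1-n}\mathbf 1_{\{|X-Y|<t/2\}}.
\]
Its integrals against $dY/s$ and against $dX/t$ are bounded. By Schur's test it defines a bounded operator on $L^2(dY/s)$. We claim that
\begin{equation}\label{kern}
t|\nabla_y\nabla G_X|\,|a(X)-a(Y)|\lesssim\eps k,\qquad\big|s^{-1}t\nabla G_X(Y)-P_s*K_X(y)\big|\lesssim k.
\end{equation}
For $|X-Y|<t/2$ this follows from \eqref{Green} and \eqref{osc}. Otherwise $|X-Y|\approx D$, and there are two cases.

If $s\le cD$ with $c$ small, we expand at $s=0$, where $\nabla G_X$ vanishes. We get $|\nabla_y\nabla G_X|\lesssim sD^{-n-1}$. We also get that both $s^{-1}t\nabla G_X$ and $P_s*K_X$ equal $K_X(y)+O(tsD^{-n-1})$.

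If $s>cD$, then \eqref{Green} gives the same bound on $\nabla_y\nabla G_X$, and $s^{-1}t|\nabla G_X|\lesssim tsD^{-n-1}$. Since $K_X$ has mean zero,
\[
|P_s*K_X(y)|\lesssim s^{-d}\int|K_X(z)|\min\{1,|z-x|/s\}\,dz\lesssim s^{-d}(t/s)^{3/4}.
\]
Together with \eqref{osc}, these bounds prove \eqref{kern}.

Since $\Theta\mathfrak g(X)=\int s\,(P_s*K_X)(y)\,g(Y)\,dY$, formula \eqref{rep} yields
\[
t|\nabla\tilde v(X)|\lesssim|\Theta\mathfrak g(X)|+\int k(X,Y)\big(\eps s|\nabla\tilde v|+s^2|g|\big)\frac{dY}s.
\]
Take norms in $L^2(dX/t)$ and use \eqref{g} and \eqref{CJ}. We obtain $\mathsf S\lesssim\eps\mathsf S+|I_0|^{1/2}$, and the first term is absorbed.
\end{proof}

Now assume the hypotheses of Theorem~\ref{T2} and fix $a\ge2$. Put
\[
V_Q=\{Y\in\Omega:\ \ell(Q)/2<\delta(Y)\le\ell(Q),\ |Y-x_Q|\le(a+1)\ell(Q)\},
\]
and let $e_Q=\ell(Q)^{-d}\int_{V_Q}|\nabla u|^2\delta$. Then $(S_au)^2\lesssim\sum_Qe_Q\mathbf 1_Q$.

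\begin{proposition}\label{P:tree}
There is $\gamma=\gamma(a,n)>0$ such that, with $w_Q=\sup_{U_Q^\gamma}w$, every tree $\mathbf T$ with top $R$ satisfies
\[
\sum_{Q\in\mathbf T}e_Q\sigma(Q)\le C\sigma(R)\sup_{Q\in\mathbf T}w_Q^2.
\]
\end{proposition}

\begin{proof}
We may assume that $\mathbf T$ is finite and that $w_Q\le1$ on $\mathbf T$. By \eqref{Cacc}, $e_Q\lesssim1$. Apply Theorem~\ref{T:corona} with $K$ large and $\eta$ small in terms of $a$ and $n$. By its packing conditions, we may assume that $\mathbf T$ is contained in one of its trees, with graph $\Sigma=\{t=\varphi(x)\}$.

We treat the parts of the $V_Q$ above $\Sigma$; the parts below are symmetric. Use the standard pullback $\rho(t,x)=(t+P_t*\varphi(x),x)$; cf.\ \cite[Section 2.4]{DHM}. It satisfies $|\nabla\rho-I|\lesssim\eta$, and the Littlewood--Paley estimate
\begin{equation}\label{rho}
\sum_{I\subset I_0}\Big(\ell(I)\sup_{\cW_I^*}|\nabla^2\rho|\Big)^2|I|\lesssim|I_0|.
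\end{equation}
Let $Q\in\mathbf T$ and let $Y\in V_Q$ lie above $\Sigma$. Then $\dist(Y,\Sigma)\approx\ell(Q)$, so $Y\in\rho(\cW_I)$ for some $I$ with $\ell(Q)/4\le\ell(I)\le4\ell(Q)$. Let $\mathcal I$ consist of all these $I$ and their ancestors of side at most $4\ell(R)$. It is a union of a bounded number of finite trees.

For each $I\in\mathcal I$ there is $Q\in\mathbf T$ with $\ell(Q)\approx\ell(I)$ and $\rho(\cW_I^*)\subset B(x_Q,C_a\ell(Q))$. The set $\rho(\cW_I^*)$ is at distance $\gtrsim\ell(Q)$ from $\Sigma$, and hence from $E$. It is joined to a point of $\Omega$ by a chain of such sets, so it lies in $\Omega$. Thus $\rho(\cW_I^*)\subset U_Q^\gamma$ for a suitable $\gamma$.

The function $v=u\circ\rho$ solves $\tilde A_{ij}\partial_i\partial_jv=\tilde B_i\partial_iv$ on these sets. Here $\tilde A$ satisfies \eqref{LH} with a comparable constant, and
\[
|\nabla\tilde A|+|\tilde B|\lesssim(|\nabla A|+|B|)\circ\rho+|\nabla^2\rho|.
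\]
By \eqref{Car} and \eqref{rho}, $\sum\alpha_I^2|I|\lesssim(1+\|\mathfrak m\|_{\mathcal C})\sigma(R)$. By \eqref{Cacc}, the averages in Lemma~\ref{L:half} are bounded. That lemma finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
Proposition~\ref{P:tree}, applied to the trees of all descendants of a cube, gives \eqref{CME}.

For \eqref{SN}, let $\mathcal N(x)=\sup_{Q\ni x}w_Q$. This is dominated by a nontangential maximal function of larger aperture, so $\|\mathcal N\|_{L^p}\lesssim\|\tilde N_au\|_{L^p}$, which we may assume finite. Let $\mathbf T_k$ consist of the cubes with $2^{k-1}<\sup_{Q'\supset Q}w_{Q'}\le2^k$. Put
\[
\mathsf S_k^2=\sum_{Q\in\mathbf T_k}e_Q\mathbf 1_Q,\qquad O_k=\{\mathcal N>2^{k-1}\}.
\]
The cubes of $\mathbf T_k$ lie in $O_k$. By Proposition~\ref{P:tree}, $\sum_{Q\in\mathbf T_k,\,Q\subset R}e_Q\sigma(Q)\lesssim4^k\sigma(R)$ for every $R$. The John--Nirenberg lemma gives $\int\mathsf S_k^{2p}\,d\sigma\lesssim2^{2kp}\sigma(O_k)$.

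Since $\mathsf S_k(x)=0$ unless $2^k<2\mathcal N(x)$, we have $S_au\lesssim\mathcal N^{1/4}\sup_k2^{-k/4}\mathsf S_k$. Hence
\[
(S_au)^p\lesssim\sum_k\mathbf 1_{O_k}\big(2^{kp/2}\mathcal N^{p/2}+2^{-kp}\mathsf S_k^{2p}\big).
\]
The integral of the right side is at most $C\int\mathcal N^p\,d\sigma$.
\end{proof}

\section{Nontangential bounds for the gradient of a potential}\label{S5}

We return to the setting and normalization of Section~\ref{S3}. Throughout this section, $\omega$ is regular and
\begin{equation}\label{FW}
\begin{gathered}
F\in C_c^1(\Omega\cap B(0,3)),\qquad|F|\le1,\qquad|\nabla F|\le1/\delta,\\
W=\Phi^T*(\di F+\omega)+c,\qquad W_r=W*\phi_r.
\end{gathered}
\end{equation}
All results hold equally with $\Phi$ in place of $\Phi^T$.

\begin{lemma}\label{L:zyg}
Let $x\in E$, $M\omega(x)\le K_1$ with $K_1\ge1$, and let $a\ge2$, $r>0$. With constants depending on $a$,
\begin{align}
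|\nabla W_r(Y)-\nabla W_{r'}(x)|&\lesssim K_1\quad\text{if }|Y-x|\le ar,\ r/a\le r'\le ar,\label{z1}\\
|W(x)-W_r(x)|+\fint_{B(x,r)}|W-W_r|&\lesssim K_1r,\label{z2}\\
|\nabla W(Y)-\nabla W_{\delta(Y)}(x)|&\lesssim K_1\quad\text{if }Y\in\Gamma_a(x).\label{z3}
\end{align}
\end{lemma}

\begin{proof}
By \eqref{k1} and \eqref{k2}, the kernel $\nabla\Phi_r(Y-Z)-\nabla\Phi_{r'}(x-Z)$ is $O(r(r+|Z-x|)^{-n})$, and its gradient in $Z$ is $O(r(r+|Z-x|)^{-n-1})$. Integrating the first bound against $|\omega|$ and the second against $|F|\le1$ gives \eqref{z1}. In the same way \eqref{z2} follows from \eqref{k2} with $k=0,1$, using Fubini's theorem for the average.

For \eqref{z3} let $r=\delta(Y)$. Outside $B(Y,r/8)$, the kernel $\nabla\Phi(Y-Z)-\nabla\Phi_r(x-Z)$ obeys the same two bounds. On $B(Y,r/4)$ it is $O(|Y-Z|^{1-n})$. There the density of $\omega$ is $O(K_1/r)$, by the definition of $\omega^*$, and $|\nabla F|\lesssim1/r$. Splitting $F$ and $\omega$ with a cutoff between these two balls gives \eqref{z3}.
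\end{proof}

The next lemma says that a Lipschitz graph passes near few bad cubes.

\begin{lemma}\label{L:graph}
Let $\mathcal U=\bigcup_{Q\in\cB}U_Q^\gamma$, and let $\Sigma$ be a Lipschitz graph with constant at most $1$. Then for $x\in E$ and $0<r\le10$,
\[
\int_{\mathcal U\cap B(x,r)}\frac{dY}{\delta(Y)+\dist(Y,\Sigma)}\le Cr^d,
\]
where $C$ depends only on $\gamma$, $\eps_0$ and structural constants.
\end{lemma}

\begin{proof}
Only cubes with $\ell(Q)\lesssim r$ and $Q\subset B(x,Cr)$ contribute. Each contributes at most $C\ell(Q)^n/(\ell(Q)+\dist(Q,\Sigma))$. The cubes with $\dist(Q,\Sigma)>\ell(Q)$ contribute at most
\[
C\int_{B(x,Cr)}\ \sum_{Q\ni y,\ \ell(Q)<\dist(y,\Sigma)}\frac{\ell(Q)}{\dist(y,\Sigma)}\,d\sigma(y)\lesssim r^d.
\]
It remains to show that the bad cubes with $\dist(Q,\Sigma)\le\ell(Q)$ form a Carleson family. Put $\ell=\ell(Q)$ and $\eta_1=\eps_0/10$. Consider the following statements inside the ball $B(x_Q,3\ell/\eps_0)$:
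\begin{itemize}
\item[(1)] $\Sigma$ and some hyperplane $\Pi$ are each within $\eta_1\ell$ of the other;
\item[(2)] $E$ is within $\eta_1\ell$ of $\Sigma$;
\item[(3)] $\Sigma$ is within $\eta_1\ell$ of $E$.
\end{itemize}
If all three hold, then $Q$ is good, with $\partial H$ a translate of $\Pi$ by $3\eta_1\ell$. The cubes failing (1) are Carleson by the bilateral weak geometric lemma for $\Sigma$ \cite[Theorem I.2.4]{DS}. Those failing (2) are Carleson by Lemma~\ref{L:pack}. For those failing (3), choose $z_Q\in\Sigma$ in the ball with $\delta(z_Q)>\eta_1\ell$. The sets $\Sigma\cap B(z_Q,\eta_1\ell/2)$ have measure $\approx\ell^d$, and they have bounded overlap because $\delta\approx\ell$ on them.
\end{proof}

Singular integrals need not be bounded on $E$, so the next result does not follow from Calder\'on--Zygmund theory on $E$. The point is that where the slope of $W$ is large, its zero set lies near a Lipschitz graph, and on that graph \eqref{weak} applies.

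\begin{proposition}\label{P:slope}
In addition to \eqref{FW}, assume that $\supp F\subset\bigcup_{Q\in\cB}U_Q^\gamma$, that $\|\omega\|_*\le1$, and that $W=0$ $\sigma$-a.e.\ in $B(0,5)$. For each $\eta\in(0,1)$ there is $K$, depending only on $\eta,\gamma,\eps_0$ and structural constants, with the following property. Outside a set of measure at most $\eta$, every $x\in E\cap B(0,4)$ satisfies
\begin{equation}\label{slope}
\begin{aligned}
\fint_{B(x,r)}|W|&\le Kr&&(0<r\le3),\\
|\nabla W(Y)|&\le C_aK&&(a\ge2,\ Y\in\Gamma_a(x),\ \delta(Y)\le3).
\end{aligned}
\end{equation}
If $F=0$, then $K$ does not depend on $\gamma$.
\end{proposition}

\begin{proof}
By \eqref{HL} we can choose $K_1\ge1$, depending on $\eta$, so that
\[
G=\{x\in E\cap B(0,4):\ W(x)=0,\ M\omega(x)\le K_1\}
\]
omits measure at most $\eta/2$ from $E\cap B(0,4)$. By \eqref{z1} and \eqref{z2},
\begin{equation}\label{tang}
|\nabla W_r(x)(y-x)|\lesssim K_1r\qquad(x,y\in G,\ |x-y|\le r).
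\end{equation}
We use the operator norm on matrices. For $K\gg K_1$, let
\[
\mathcal Z=\Big\{x\in G:\ \sup_{0<r\le1}|\nabla W_r(x)|>K\Big\}.
\]
We shall prove $\sigma(\mathcal Z)\lesssim K_1/K$. This suffices, since Lemma~\ref{L:zyg} gives \eqref{slope} on $G\setminus\mathcal Z$ with a multiple of $K$ in place of $K$.

\emph{First stopping time.} By \eqref{k1}, $|\nabla W_1|\lesssim1$. For $x\in\mathcal Z$ let $s_x$ be the largest $r\le1$ with $|\nabla W_r(x)|=K/2$. Vitali's lemma gives disjoint balls $B(x_j,s_j)$, with $s_j=s_{x_j}$, such that $\mathcal Z$ is the union of the sets
\[
\mathcal Z_j=\{x\in\mathcal Z:\ |x-x_j|<3s_j,\ s_x\le2s_j\}.
\]
As $\sum s_j^d\lesssim1$, it is enough to show $\sigma(\mathcal Z_j)\lesssim s_j^dK_1/K$. Fix $j$, and write $s=s_j$ and $P=\nabla W_s(x_j)$, so that $|P|=K/2$.

\emph{Second stopping time.} Let $x\in\mathcal Z_j$. By \eqref{z1}, $|\nabla W_r(x)-P|\lesssim K_1$ for $s\le r\le6s$. On the other hand, $|\nabla W_r(x)|>K$ for some $r<s_x\le2s$. So there is a largest $r_x<s$ with $|\nabla W_{r_x}(x)-P|=K/10$, and
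\begin{equation}\label{cone}
|\nabla W_r(x)-P|\le K/10\qquad(r_x\le r\le6s).
\end{equation}
Choose disjoint balls $B(y_i,r_i)$, with $y_i\in\mathcal Z_j$ and $r_i=r_{y_i}$, whose fivefold dilates cover $\mathcal Z_j$. For $i\ne i'$ the number $r=|y_i-y_{i'}|$ lies in $[r_i,6s]$. By \eqref{tang} and \eqref{cone}, $|P(y_i-y_{i'})|\le Kr/4$.

Take a unit vector $e$ with $|P^Te|=K/2$, and let $\mathbf n=P^Te/|P^Te|$. Then
\[
|\mathbf n\cdot(y_i-y_{i'})|\le\tfrac12|y_i-y_{i'}|.
\]
So all the $y_i$ lie on a graph $\Sigma$ over $\mathbf n^\perp$ with Lipschitz constant at most $1$.

\emph{The estimate on $\Sigma$.} Let $z\in\Sigma\cap B(y_i,r_i)$. By \eqref{z1},
\[
|\nabla W_{r_i}(z)-\nabla W_s(z)|\ge K/20.
\]
The difference on the left is the integral of $\nabla(\Phi_{r_i}-\Phi_s)^T$ against $\omega$, plus that of $\nabla^2(\Phi_{r_i}-\Phi_s)^T$ against $F$. Let $B^*=B(x_j,10s)$. By \eqref{k2}, the integrals over the complement of $B^*$ are $O(K_1)$. For $Y\in B^*$ we use \eqref{k1} and the inequality $\delta(Y)\le|Y-z|+r_i$. This gives
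\[
K\lesssim\sup_{r>0}\big|\nabla\Phi_r^T*(\mathbf 1_{B^*}\omega)(z)\big|+\int_{B^*}\frac{|F(Y)|\,dY}{(\delta(Y)+|Y-z|)^n}.
\]
We have $|\omega|(B^*)\lesssim K_1s^d$, and \eqref{weak} applies to the first term. The integral of the second term over $z\in\Sigma$ is at most
\[
C\int_{B^*}\frac{|F(Y)|\,dY}{\delta(Y)+\dist(Y,\Sigma)}\lesssim s^d,
\]
by Lemma~\ref{L:graph}. Consequently
\[
\sigma(\mathcal Z_j)\lesssim\sum_ir_i^d\lesssim\mathcal H^d\Big(\Sigma\cap\bigcup_iB(y_i,r_i)\Big)\lesssim\frac{K_1}Ks^d.\qedhere
\]
\end{proof}

\section{Potentials are nearly affine at most bad cubes}\label{S6}

We first show that if $W$ is not nearly affine at a bad cube, then its second derivatives can be detected inside $\Omega$. No equation is needed for this.

\begin{lemma}\label{L:comp}
Given $K$ and $\theta$, there is $\gamma\in(0,1/10)$, depending also on $\eps_0$, $n$, $N$ and the Ahlfors regularity constant, with the following property. Let $Q\in\cB$ and $\ell=\ell(Q)<\gamma\diam E$. Let $W\in L^1_{\rm loc}(\R^n)\cap C^1(\Omega)$ vanish a.e.\ in $B(x_Q,2\ell/\gamma)\setminus\Omega$. Assume $|\nabla W|\le K$ on $U_Q^\gamma$, and
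\begin{equation}\label{lin}
\fint_{B(z,t)}|W|\le Kt\qquad\big(z\in E\cap B(x_Q,\ell/\gamma),\ \gamma\ell\le t\le\ell/\gamma\big).
\end{equation}
If $W$ is not $\theta$-affine at $Q$, then there are an index $k$ and a field $F_Q\in C_c^1(U_Q^\gamma)$ with
\begin{equation}\label{FQ}
|F_Q|\le1,\qquad|\nabla F_Q|\le1/\ell,\qquad\int\di F_Q\cdot\partial_kW\ge\gamma\ell^d.
\end{equation}
\end{lemma}

\begin{proof}
Otherwise there are counterexamples $(\Omega_i,E_i,Q_i,W_i)$ with $\gamma_i\to0$. Rescale so that $x_{Q_i}=0$ and $\ell=1$. Along a subsequence, $\delta_i=\dist(\cdot,E_i)$ converges locally uniformly to the distance $\delta_\infty$ from a closed set $E_\infty\ni0$.

For fixed $0<t<R$ and large $i$, the set $\{\delta_i<t\}\cap B(0,R)$ is covered by $O((R/t)^d)$ balls of radius $2t$ centered on $E_i$. So its volume is $O(tR^d)$, and by \eqref{lin} the integral of $|W_i|$ over it is $O(Kt^2R^d)$. In particular $E_\infty$ is Lebesgue null.

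Consider a closed ball disjoint from $E_\infty$. For each large $i$, either it lies in $U_{Q_i}^{\gamma_i}$ or $W_i=0$ a.e.\ on it. In both cases $W_i$ is $K$-Lipschitz there. It follows that a subsequence of $W_i$ converges in $L^1_{\rm loc}(\R^n)$ to some $W$. Since \eqref{FQ} fails for all fields and indices, $\nabla^2W=0$ on every such ball. Hence $W$ is affine on each component of $\R^n\setminus E_\infty$. The bound \eqref{lin} passes to the limit and gives $|W|\lesssim K\delta_\infty$.

The limit $W$ does not agree a.e.\ on $B(0,2)$ with an affine map, since no $W_i$ is $\theta$-affine at $Q_i$. In particular, there is a component $D$ meeting $B(0,2)$ on which $W$ equals an affine map $P\not\equiv0$. As $P$ vanishes on the nonempty set $\partial D$, that set lies in a hyperplane $\Pi$. So $D$ contains each open half-space bounded by $\Pi$ that it meets. Let $H\subset D$ be such a half-space meeting $B(0,2)$.

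If some point of $\Pi$ were not in $E_\infty$, it would belong to $D$. Then $D$ would contain both half-spaces, and $W=P$ a.e., which is excluded. Therefore $\Pi\subset E_\infty$ and $H\cap E_\infty=\emptyset$. Moreover $\dist(0,\Pi)<2$, because $0\notin H$. The half-space $\{Y\in H:\dist(Y,\Pi)>\eps_0/2\}$ now shows that $Q_i$ is $\eps_0$-good for large $i$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:aff}]
In this proof constants may depend on $T,\theta,\eta,\eps_0$, but not on $J$ or on the tower.

\emph{Step 1: selection of cubes.} Apply Proposition~\ref{P:slope} to $W/T$, with $F=0$. We obtain a set $G_1$, omitting measure at most $\eta/4$ from $E\cap B(0,4)$, on which $W$ satisfies \eqref{slope} with some constant $K$. Let $\gamma$ be given by Lemma~\ref{L:comp} for $\theta$ and a large structural multiple of $K$.

Call a cube $Q\subset Q_0$ \emph{admissible} if $\ell(Q)\le\gamma$ and each point of $E\cap B(x_Q,2\ell(Q)/\gamma)$ is within $\gamma\ell(Q)$ of $G_1$. By Lemma~\ref{L:pack}, the cubes in $Q_0$ that meet $G_1$ and are not admissible have total measure $O(1)$.

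If $Q$ is admissible, each $Y\in U_Q^\gamma$ lies in $\Gamma_2(x)$ for some $x\in G_1$, and each ball in \eqref{lin} lies in a ball $B(x,2t)$ with $x\in G_1$. So \eqref{slope} gives the hypotheses of Lemma~\ref{L:comp}. That lemma assigns an index $k$ and a field $F_Q$ to each admissible cube of the tower at which $W$ is not $\theta$-affine. Let $\mathcal N_k$ be the family of these cubes with index $k$.

\emph{Step 2: a second potential.} Fix $k$ and put $F'=c\sum_{Q\in\mathcal N_k}F_Q$. By bounded overlap we can choose $c=c(\gamma)>0$ so that $|F'|\le1$ and $|\nabla F'|\le1/\delta$. The field $F'$ is supported in $B(0,2)$, and $[F']\le CJ$. Put $\Psi_J=\Psi(CJ)$, so that $\Psi_J=o(J)$.

Lemma~\ref{L:dual}, with $\Phi$ and $\Phi^T$ interchanged, gives a regular $\omega'$ with $\|\omega'\|_*\le\Psi_J$ and a potential $W'$ vanishing $\sigma$-a.e.\ in $B(0,5)$, such that
\[
\cL W'=\di F'+\omega'.
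\]
Apply Proposition~\ref{P:slope} to $W'/\Psi_J$. Doing this for every $k$, we obtain a set $G\subset Q_0\cap G_1$ with $\sigma(Q_0\setminus G)\le\eta/2$, on which each $W'$ satisfies \eqref{slope} with constant $C\Psi_J$. We may assume $G\ne\emptyset$.

\emph{Step 3: a cutoff.} Let $\mathfrak d=\rho+\dist(\cdot,G)$, where $\rho>0$ is smaller than the lengths of all cubes of the tower. On $\Omega$ put $\chi=\zeta\,\xi(\delta/\mathfrak d)$. Here $\zeta\in C_c^\infty(B(0,3))$ equals $1$ on $B(0,2)$, and $\xi$ increases smoothly from $0$ on $[0,\gamma^2/6]$ to $1$ on $[\gamma^2/3,\infty)$.

The function $\chi$ is Lipschitz with compact support in $\Omega$. Each point of its support lies in $\Gamma_{7/\gamma^2}(x)$ for some $x\in G$. Hence
\begin{equation}\label{bds}
|\nabla W|\lesssim1,\qquad|\nabla W'|\lesssim\Psi_J\qquad\text{on }\supp\chi.
\end{equation}
We claim that $\int|\nabla\chi|\lesssim1$. Let $\mathcal T=\{Y\in\Omega\cap B(0,3):\gamma^2/6\le\delta/\mathfrak d\le\gamma^2/3\}$. If $Y\in\mathcal T\cap\Gamma_2(y)$, then $\mathfrak d(y)\approx\mathfrak d(Y)$, and so $\delta(Y)\approx\mathfrak d(y)$. Therefore
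\[
\int_{\mathcal T}\frac{dY}\delta\lesssim\int_{B(0,9)}\int_{\mathcal T\cap\Gamma_2(y)}\frac{dY}{\delta^n}\,d\sigma(y)\lesssim1.
\]
The claim follows, since $|\nabla\chi|\lesssim|\nabla\zeta|+\delta^{-1}\mathbf 1_{\mathcal T}$.

\emph{Step 4: the Rellich identity.} Both potentials belong to $W^{2,2}_{\rm loc}(\Omega)$, and there
\begin{multline*}
\cL W'\cdot\partial_kW+\cL^*W\cdot\partial_kW'\\
=\partial_i(A_{ij}\partial_jW'\cdot\partial_kW)+\partial_j(A_{ij}\partial_kW'\cdot\partial_iW)-\partial_k(A_{ij}\partial_jW'\cdot\partial_iW).
\end{multline*}
Multiply by $\chi$, integrate, and use \eqref{bds}:
\begin{equation}\label{Rel}
\Big|\int\chi\di F'\cdot\partial_kW\Big|\lesssim\|\omega'\|_*+\Psi_J\|\nu\|_*+\Psi_J\int|\nabla\chi|\lesssim\Psi_J.
\end{equation}

If $Q\in\mathcal N_k$ meets $G$, then $\mathfrak d\le3\ell(Q)/\gamma$ on $U_Q^\gamma$, so $\chi=1$ there. By \eqref{FQ}, such a cube contributes at least $c\gamma\ell(Q)^d$ to the integral on the left of \eqref{Rel}.

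Suppose instead that $Q$ misses $G$ while $U_Q^\gamma$ meets $\supp\chi$. Then $a_0\ell(Q)\le\dist(x_Q,G)\lesssim\ell(Q)$. These cubes have total measure $O(1)$ by Lemma~\ref{L:pack}, and each contributes $O(\ell(Q)^d)$ by \eqref{bds}. We conclude that
\[
\sum_{Q\in\mathcal N_k,\ Q\cap G\ne\emptyset}\sigma(Q)\lesssim\Psi_J.
\]

Sum over $k$ and add the cubes that are not admissible. We find that the cubes of the tower that meet $G$, and at which $W$ is not $\theta$-affine, have total measure at most $C\Psi_J$. By Chebyshev's inequality, the points of $G$ lying in more than $\eta J$ of them have measure at most $C\Psi_J/(\eta J)$. This is less than $\eta/2$ for large $J$.
\end{proof}

\section{Proof of Corollary \ref{C1}}\label{S7}

For the operator \eqref{Lame},
\[
A_{ij}^{\alpha\beta}p^\alpha p^\beta q_iq_j=\mu|p|^2|q|^2+(\lambda+\mu)(p\cdot q)^2\ge\min\{\mu,\lambda+2\mu\}\,|p|^2|q|^2.
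\]
So \eqref{LH} holds. For constant moduli the operator is $\mu\Delta+(\lambda+\mu)\nabla\di$, which equals its transpose.

A complex scalar operator $a_{ij}\partial_i\partial_j$ is equivalent to the real $2\times2$ system with
\[
A_{ij}=\begin{pmatrix}\operatorname{Re}a_{ij}&-\operatorname{Im}a_{ij}\\ \operatorname{Im}a_{ij}&\operatorname{Re}a_{ij}\end{pmatrix}.
\]
Its Legendre--Hadamard form is $|p|^2\operatorname{Re}a_{ij}q_iq_j$, so \eqref{LH} holds again. The transposed system corresponds to $\overline{a_{ij}}\partial_i\partial_j$, whose solutions are the complex conjugates of the original ones.

In both cases \eqref{CME} for $\cL$ is equivalent to \eqref{CME} for $\cL^*$. The corollary therefore follows from Theorem~\ref{T1}.\qed

\end{document}
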